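\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Op}{Op}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sub-Weyl bounds of Eisenstein series]{Hybrid sub-Weyl bounds for class group $L$-functions and uniform sup norm and moment bounds of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on the whole fundamental domain the Eisenstein series $E(z,1/2+it)$ differs from its constant term by
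$$O_\eps\big((|t|+1)^{5/16+\eps}\big),$$
which improves Nordentoft's bound $y^{1/2}(|t|+1)^{1/3+\eps}$ in both variables. We also bound a discrete $32$nd moment in $z$. For class group $L$-functions of imaginary quadratic fields this gives a bound below the Weyl exponent in $t$, which for $|D|\le t^2$ is subconvex in the discriminant as well. Finally we prove Nordentoft's uniform sup norm conjecture for $y\ge(|t|+1)^{19/39}$.
\end{abstract}
\maketitle

\section{Introduction}
We study the size of the Eisenstein series $E(z,s)$ for $\mathrm{PSL}_2(\Z)$ on the line $s=1/2+it$, uniformly for $z=x+iy$ in the standard fundamental domain $\F$, and the consequences for class group $L$-functions.

\subsection{Class group $L$-functions}
Let $K$ be an imaginary quadratic field of discriminant $D$ with $\omega_K$ roots of unity, and let $\chi$ be a character of its class group. Hecke's formula \cite[(22.58)]{IK} states that
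\begin{equation}\label{hecke}
L_K(s,\chi)=\frac{2^{s+1}\zeta(2s)|D|^{-s/2}}{\omega_K}\sum_{\mathfrak a}\chi(\mathfrak a)E(z_{\mathfrak a},s),
\end{equation}
where $z_{\mathfrak a}\in\F$ runs through the Heegner points. Subconvexity in $D$ is due to Duke, Friedlander and Iwaniec \cite{DFI}, and subconvexity in both aspects to Michel and Venkatesh \cite{MV}; see Yang \cite{Ya} for recent explicit exponents. Nordentoft \cite{No} combined (\ref{hecke}) with a sup norm bound and obtained $L_K(1/2+it,\chi)\ll_\eps|D|^{1/4+\eps}(|t|+1)^{1/3+\eps}$. For a fixed cusp form of level one, the Weyl exponent $1/3$ in the $t$-aspect has been lowered in \cite{HMSS}.

\subsection{The sup norm problem}
On compact sets the method of Iwaniec and Sarnak \cite{IS} gives $E(z,1/2+it)\ll(|t|+1)^{5/12+\eps}$. Young \cite{Yo} lowered the exponent to $3/8$, and Blomer \cite{Bl}, following Titchmarsh \cite{Ti}, to $1/3$. On all of $\F$ one has the bound $y^{1/2}+(|t|+1)^{3/8+\eps}$ of Huang and Xu \cite{HX}, and the main theorem of \cite{No},
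\begin{equation}\label{nord}
E(z,1/2+it)\ll_\eps y^{1/2}(|t|+1)^{1/3+\eps}.
\end{equation}
Nordentoft conjectures that
\begin{equation}\label{conj}
E(z,1/2+it)\ll_\eps y^{1/2}(|t|+1)^{\eps},\qquad z\in\F.
\end{equation}

\subsection{Statement of results}
Let $E^\circ(z,s)=E(z,s)-y^s-\varphi(s)y^{1-s}$ be the Eisenstein series with its constant term removed, and recall that $|\varphi(1/2+it)|=1$.

\begin{thm}\label{main}
For all $z\in\F$, $t\in\R$ and $\eps>0$ we have
$$E^\circ(z,1/2+it)\ll_\eps(|t|+1)^{5/16+\eps}.$$
In particular $E(z,1/2+it)\ll_\eps y^{1/2}+(|t|+1)^{5/16+\eps}$.
\end{thm}

In the normalization of (\ref{nord}), the same bound holds for an $\ell^{32}$-norm over many points. We call $\mathcal Z\subset\F$ \emph{separated} if its points have mutual hyperbolic distance at least $(|t|+1)^{-1}$.

\begin{thm}\label{moment}
For every separated set $\mathcal Z\subset\F$ and $\eps>0$ we have
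$$\sum_{z\in\mathcal Z}\big|y^{-1/2}E^\circ(z,1/2+it)\big|^{32}\ll_\eps(|t|+1)^{10+\eps}.$$
\end{thm}

Thus on a compact set the $L^{32}$-norm of $E(\cdot,1/2+it)$ is $\ll(|t|+1)^{1/4+\eps}$. The trivial estimate of the Fourier expansion gives (\ref{conj}) for $y\ge(|t|+1)^{1/2}$, and we extend this range.

\begin{thm}\label{range}
The bound (\ref{conj}) holds for $y\ge(|t|+1)^{19/39}$.
\end{thm}

\subsubsection{Hybrid bounds for class group $L$-functions}
Since Theorem \ref{moment} controls many Heegner points at once, it also saves a power of the discriminant.

\begin{cor}\label{hybrid}
For $K$ imaginary quadratic, $\chi$ a class group character and $|t|\ge1$ we have
$$L_K(1/2+it,\chi)\ll_\eps|Dt|^\eps\big(|D|^{15/64}|t|^{5/16}+|D|^{1/4}|t|^{9/32}\big)$$
and $\sum_\chi|L_K(1/2+it,\chi)|^2\ll_\eps|D|^{1/2+\eps}|t|^{5/8+\eps}$.
\end{cor}

\begin{remark}
We leave out real quadratic fields, because there Hecke's formula contains the factor $\Gamma(s)/\Gamma(s/2)^2$, which has size $|t|^{1/2}$ on the critical line.
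\end{remark}

\begin{remark}
We write the relevant exponential sum as the integral of a theta function along a torus orbit in a quotient of the Jacobi group of $\mathrm{Sp}_4$, and we bound the $32$nd moment of this integral over the quotient by decoupling. A large value persists along the orbit, and so a moment bound gives a pointwise one. This last idea is Vinogradov's (see \cite{HB}). The use of theta transformations goes back to Bombieri and Iwaniec \cite{BI}, and Bourgain \cite{Bo} brought decoupling into their method. Bounding theta functions by the height of a symplectic lattice follows \cite{Go,MW}, and our weights are modelled on the refined decoupling of \cite{GIOW}. The decoupling inequality itself is proved by the method of \cite{BG,BDG}, as organized by Guo and Zorin-Kranich \cite{GZ}.
\end{remark}

We write $e(\alpha)=e^{2\pi i\alpha}$, and $\Av$ denotes an average. For bounded $t$ the theorems follow from the Fourier expansion, so by symmetry we assume that $t$ is large and positive. We put $T=t/\pi$, fix a small $\eps>0$, and write $A\la B$ for $A\ll_\eps T^{O(\eps)}B$.

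\section{From moment bounds to subconvexity}

\begin{proof}[Proof of Corollary \ref{hybrid}]
The Heegner points have heights $y_{\mathfrak a}=\sqrt{|D|}/2a$ with integers $1\le a\ll\sqrt{|D|}$, and each $a$ occurs $O(|D|^\eps)$ times \cite[Chapter 22]{IK}. Hence $\sum y_{\mathfrak a}\ll|D|^{1/2+\eps}$. The second assertion now follows from (\ref{hecke}), orthogonality and Theorem \ref{main}.

The same count shows that a ball of radius $1/t$ contains $\ll|D|^\eps(1+|D|^{1/2}/t)$ Heegner points, so they can be split into this many separated sets. H\"older's inequality and Theorem \ref{moment} give
$$\sum_{\mathfrak a}|E^\circ(z_{\mathfrak a},1/2+it)|\ll|Dt|^\eps\Big(\sum_{\mathfrak a}y_{\mathfrak a}^{16/31}\Big)^{31/32}\big(t^{10}+|D|^{1/2}t^9\big)^{1/32}.$$
The constant terms contribute $O(|D|^{1/2+\eps})$. Inserting this in (\ref{hecke}) proves the first assertion.
\end{proof}

\section{Uniform bounds of Eisenstein series}
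In this section we treat large $y$ directly and reduce the remaining range to an exponential sum in two variables.

\subsection{Bounds high in the cusp following Heath-Brown}
Let $k\ge3$ and $\sigma=1/(k(k-1))$. By \cite[Theorem 1]{HB}, if $f$ is smooth and real with $|f^{(k)}|\asymp\lambda$ on an interval of length at most $N$, where $N\geq1$, then the sum of $e(f(n))$ over the interval is
\begin{equation}\label{hb}
\ll N^{1+\eps}\big(\lambda^\sigma+N^{-\sigma}+N^{-2\sigma}\lambda^{-2\sigma/k}\big).
\end{equation}

\begin{lemma}\label{cusp}
Let $z\in\F$, $X=t/(2\pi y)$ and $k\in\{4,5\}$. Then
$$E^\circ(z,1/2+it)\la X^{1/2}\big((tX^{-k/2})^\sigma+X^{-\sigma/2}+t^{-2\sigma/k}\big)+\min(y,t)^{1/2}t^{-1/3}+1.$$
\end{lemma}

\begin{proof}
The Fourier expansion, Stirling's formula and $\zeta(1+2it)^{-1}\la1$ give
$$E^\circ(z,1/2+it)\la y^{1/2}\Big|\sum_{a,b\ge1}(a/b)^{it}e^{\pi t/2}K_{it}(t\xi)\cos(2\pi abx)\Big|,\qquad\xi=ab/X.$$
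By the uniform Airy expansion of \cite{Ba},
$$e^{\pi t/2}K_{it}(t\xi)=\mathbf 1_{\xi<1-t^{-2/3}}\frac{\sqrt{2\pi}\sin(\frac\pi4+tH(\xi))}{t^{1/2}(1-\xi^2)^{1/4}}+O\Big(\frac{t^{-1/3}}{(1+t^{2/3}|1-\xi|)^{7/4}}\Big),$$
where $H(1)=0$ and $H'(\xi)=-\sqrt{1-\xi^2}/\xi$. By the divisor bound, the error terms and the main terms with $ab\ge X-\sqrt X$ contribute $\la\min(y,t)^{1/2}t^{-1/3}+1+X^{1/8}$, which is acceptable.

By symmetry it remains to treat $b\ge a$. Fix $a\le\sqrt X$ and put $B=X/a$, so that $\xi=b/B$. We must bound sums $\sum_b(1-\xi^2)^{-1/4}e(f(b))$, where
$$2\pi f'(b)=\pm t(1+1/v)/b\pm2\pi ax,\qquad v=\pm(1-\xi^2)^{-1/2}.$$
We have $2\pi f^{(k)}(b)=\pm tb^{-k}R_k(v)$ with $R_2=-1-v$ and $R_{k+1}=(v^3-v)R_k'-kR_k$. So $R_k$ is a polynomial of exact degree $2k-3$.

Divide the range dyadically according to the distance $\varrho$ from $\xi$ to the set consisting of $0$, $1$ and the zeros of $R_k(v)$. Apart from $O(1)$ bounded terms this gives $O(\log t)$ intervals of length $\ll\varrho B$. On each of them the weight is $\ll\varrho^{-1/4}$ and $|f^{(k)}|\asymp\varrho^jtB^{-k}$ for some $-k\le j\le3k$. After partial summation and (\ref{hb}), each of the three terms carries a positive power of $\varrho$, because $3/4>\max(k\sigma,8\sigma)$. The sum over $b$ is therefore $\la B((tB^{-k})^\sigma+B^{-\sigma}+t^{-2\sigma/k})$. We sum over $a$ and multiply by $(y/t)^{1/2}\asymp X^{-1/2}$.
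\end{proof}

\subsection{Reduction to an exponential sum}
Let $y\le T^{1/3}$ and $\Lambda=y^{-1/2}(\Z+\Z z)$. Then $2\zeta(2s)E(z,s)$ is the Epstein zeta function $\sum_{\lambda\in\Lambda\setminus0}|\lambda|^{-2s}$. The approximate functional equation \cite[Theorem 5.3]{IK}, used as in \cite{Bl,No}, and a smooth dyadic partition give
\begin{equation}\label{afe}
E(z,1/2+it)\la1+\sum_M|Z(z,M)|,\qquad Z(z,M)=\sum_{\lambda\in\Lambda}b\Big(\frac{|\lambda|}M\Big)\frac{e(T\log|\lambda|)}{|\lambda|}.
\end{equation}
Here $M$ runs over the powers of two in $[T^{-1},T^{1/2+\eps}]$. The function $b$ depends on $M$ and $t$ but not on $z$, is supported in $[1/2,2]$, and has uniformly bounded derivatives of each order. Counting lattice points gives
\begin{equation}\label{triv}
Z(z,M)\ll M+y^{1/2}.
\end{equation}

\begin{prop}\label{mainprop}
Let $T^{1/4}\le M\le T^{1/2+\eps}$.
\begin{enumerate}
\item If $\mathcal Z$ is separated and $y\le T^{1/3}$ on $\mathcal Z$, then $\sum_{z\in\mathcal Z}y^{-16}|Z(z,M)|^{32}\la T^{10}$.
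\item If $y\le T^{7/22}$ and $M\ge T^{1/3}y^{1/2}$, then $Z(z,M)\la T^{5/16}$.
\item If $y\le T^{7/22}$ and $M\le T^{1/3}y^{1/2}$, then $Z(z,M)\la T^{5/16}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{moment} assuming Proposition \ref{mainprop}]
For $y\le T^{7/22}$, Theorem \ref{main} follows from (\ref{afe}), (\ref{triv}) and parts (2) and (3). For larger $y$ we have $X\ll t^{15/22}$, and Lemma \ref{cusp} with $k=4$ gives
$$E^\circ(z,1/2+it)\la t^{1/12}X^{1/3}+X^{11/24}+X^{1/2}t^{-1/24}+t^{1/6}\ll t^{5/16}.$$
A separated set has $O(T^2)$ points in each dyadic range of $y$. So in Theorem \ref{moment} the points with $y\ge T^{1/8}$ are covered by Theorem \ref{main}. For the other points we use (\ref{afe}), together with (\ref{triv}) if $M\le T^{1/4}$ and part (1) otherwise.
\end{proof}

\section{A decoupling inequality in two variables}
For $1\le k\le4$ let $\mathcal V_k$ be the space of real-valued polynomials in $u,\bar u$ of degree at most $k$ in which $u^3\bar u$ and $u\bar u^3$ do not occur. It is invariant under the similarities $u\mapsto au+b$ of $\C$. We identify $V_k=\mathcal V_k/\R$ with the polynomials vanishing at $0$, fix a Euclidean norm on it, and put $n_k=\dim V_k$. Thus
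$$(n_k)=(2,5,9,12),\quad\text{and we set}\quad(p_k)=(2,8,20,32),\quad(q_k)=(2,\tfrac{16}5,4,4).$$
Note that $p_{l+1}-p_l=(l+1)(n_{l+1}-n_l)$.

Extend each frequency $\xi\in V_k^*$ to $\mathcal V_k$ by $\xi(1)=1$. For a fixed constant $C_0\ge1$ and a square $\theta\subset\C$ put
$$\Pi_\theta=\{\xi:|\xi(h)|\le C_0\sup\nolimits_\theta|h|\text{ for all }h\in\mathcal V_k\}.$$
These sets increase with $\theta$ and are compatible with similarities. Suppose that $\theta\subset[0,1]^2$ has side $\delta$. Then $\Pi_\theta$ contains the evaluation maps at the points of $\theta$, and passing to its $O(\delta^k)$-neighbourhood only enlarges $C_0$.

\begin{thm}\label{dec}
Let $\theta$ run through the dyadic squares of side $\delta$ in $[0,1]^2$, and let $f_\theta:V_k\to\C$ have Fourier support in $\Pi_\theta$. Then
$$\Big\|\sum_\theta f_\theta\Big\|_{p_k}\ll_{\eps,C_0}\delta^{-1-\eps}\big(\Av_\theta\|f_\theta\|_{p_k}^{q_k}\big)^{1/q_k}.$$
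\end{thm}

For $k=1$ this is Plancherel's theorem. We argue by induction on $k$, and write $V,n,p,q$ for $V_k,n_k,p_k,q_k$.

\subsection{Two known inequalities}
The first is decoupling for the moment curve \cite{BDG} (see also \cite{GZ}). Define $\Pi_\theta$ as above, but for intervals $\theta\subset[0,1]$ of length $1/J$ and all real polynomials of degree at most $k$ in one variable. Then for $r\ge k(k+1)$,
\begin{equation}\label{bdg}
\Big\|\sum f_\theta\Big\|_r\ll J^{\frac12-\frac{k(k+1)}{2r}+\eps}\Big(\sum\|f_\theta\|_r^2\Big)^{1/2}.
\end{equation}
By Minkowski's inequality, both (\ref{bdg}) and the induction hypothesis may be applied along the cosets of a subspace of $V$.

The second is the Kakeya--Brascamp--Lieb inequality \cite[Theorem 1.2]{BBFL}, combined with the finiteness criterion of \cite{BCCT}. Let $\pi_1,\dots,\pi_m:\R^n\to\R^{n'}$ be linear surjections with $mn'\ge n$ and
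\begin{equation}\label{blc}
n'\dim W\le n\,\Av_i\dim\pi_iW\quad\text{for all subspaces }W.
\end{equation}
Let $F_i$ be a non-negative combination, with coefficient sum $c_i$, of indicator functions of $r$-neighbourhoods of affine subspaces whose directions are sufficiently close to $\ker\pi_i$. Then on any ball $B$ of radius $r/\sigma\ge r$,
\begin{equation}\label{kbl}
\Av_B\prod_iF_i^{n/(mn')}\ll\sigma^{-\eps}\prod_i(\sigma^{n'}c_i)^{n/(mn')}.
\end{equation}

\subsection{Transversality}
By a \emph{curve} we mean the zero set of a non-zero real polynomial of degree at most $15$ on $\R^2$. Let $K$ be a large power of two. Distinct closed dyadic squares $R_1,\dots,R_m$ of side $1/K$ are called \emph{transverse} if no curve meets more than $m/100$ of them. Let $\pi_v^l:V\to\R^{n_l}$ record the derivatives of orders $1,\dots,l$ at $v\in\C$.

\begin{lemma}\label{trans}
If $R_1,\dots,R_m$ are transverse, $v_i\in R_i$ and $1\le l<k$, then the maps $\pi^l_{v_i}$ satisfy (\ref{blc}).
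\end{lemma}

\begin{proof}
We may assume $0\ne W\ne V$. Let first $l\le2$, and let $r(W)$ be the generic value of $\dim\pi_v^lW$. It is attained outside a curve, namely the zero set of a minor. Since $nr(W)\le60$, it suffices to show that $nr(W)>n_l\dim W$.

For $l=1$ this is clear if $r(W)=2$. If $r(W)=1$, then near a generic point all elements of $W$ are constant on the level curves of one of them. They are thus determined by their restrictions to a transversal line, and $\dim W\le k<n/2$.

For $l=2$ we use $r(W+W')+r(W\cap W')\le r(W)+r(W')$. It shows that $5\dim W-nr(W)$ has a unique largest maximizer, which is then invariant under similarities. The complexification of an invariant subspace is spanned by monomials, and is closed under conjugation and differentiation. If it does not contain $u^2$, then $r(W)=\dim W$. If it contains $u^2$ but not $u\bar u$, then $r(W)=4$ and $\dim W\le2k$. Otherwise $r(W)=5$. Hence $5\dim W\le nr(W)$ for all $W$. As $n\in\{9,12\}$ is prime to $5$, the inequality is strict for $0\ne W\ne V$.

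Finally let $l=3$ and $k=4$. We must show that $\Av_i\dim(W\cap\ker\pi^3_{v_i})\le\frac14\dim W$. Complexify, and filter $V_\C$ by the holomorphic polynomials and by the harmonic polynomials. The three graded pieces have dimension $4$. In them $\ker\pi_v^3$ induces the lines spanned by $(u-v)^4$, $(\bar u-\bar v)^4$ and $|u-v|^4$. As $v$ varies each line spans its piece, so it lies in a given proper subspace only for $v$ on a curve. The required inequality therefore holds in each graded piece, and we add the three inequalities.
\end{proof}

\begin{lemma}\label{narrow}
Let $f_R$ have Fourier support in $\Pi_R$, and let $f_R=0$ unless $R$ meets a given curve. Then $\|\sum f_R\|_p\ll K^{0.99}(\Av_R\|f_R\|_p^q)^{1/q}$, where the average is over all $K^2$ squares.
\end{lemma}

\begin{proof}
In the unit square the curve consists of $O(1)$ points and $O(1)$ graphs over a coordinate axis, with slope at most $1$ and with monotone second derivative of constant sign. Dividing dyadically by the size of the second derivative, we get $O(\log K)$ arcs. Each has length $O(1/K)$, or has length $O(\ell)$ and curvature $O(1/\ell)$ for some $1/K\le\ell\le1$.

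In the second case put $J=K\ell$ and $(\ell_0,\dots,\ell_3)=\ell\cdot(J^{-1/8},J^{-1/4},J^{-1/2},J^{-1})$. Cauchy--Schwarz passes to arcs of length $\ell_0$ at the cost $J^{1/16}$. An arc of length $\ell_i$ lies within $O(\ell_{i+1})$ of a line, which we may take to be $\R$. We apply (\ref{bdg}) along the span of $\Re u,\dots,\Re u^k$, after rescaling, to pass to arcs of length $\ell_{i+1}$. Altogether
$$\Big\|\sum f_R\Big\|_p\ll K^{\kappa+\eps}\Big(\sum\|f_R\|_p^2\Big)^{1/2},\qquad\kappa=\frac1{16}+\frac78\Big(\frac12-\frac{k(k+1)}{2p}\Big).$$
There are $O(K)$ non-zero terms, so H\"older's inequality gives the lemma with exponent $\kappa+1/2+1/q+\eps$. For $k=2,3,4$ the number $\kappa+1/2+1/q$ equals $63/64$, $79/80$ and $125/128$.
\end{proof}

\subsection{Proof of Theorem \ref{dec}}
Normalize $\Av_\theta\|f_\theta\|_p^q=1$ and put $f_\tau=\sum_{\theta\subset\tau}f_\theta$. Let $\Dec(\delta)$ be the best constant, and let $1+\eta$ be the infimum of the exponents $e$ with $\Dec(\delta)\ll\delta^{-e}$. Suppose that $\eta>0$.

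Let $\|\cdot\|_{r,x,\rho}$ be the $L^r$-norm for the probability measure on $V$ proportional to $(1+|h-x|/\rho)^{-100}dh$. For transverse squares, $2\le r\le p$, $1\le j\le k$ and small $b>0$ define
$$A(r,b,j)=\delta^{-b}\Big\|\prod_{i=1}^m\big(\Av_{\tau\subset R_i}\|f_\tau\|_{r,x,\delta^{-jb}}^q\big)^{1/(qm)}\Big\|_{L^p(dx)},$$
where $\tau$ runs over the dyadic squares of side $\asymp\delta^b$. Let $e(r,b,j)$ be the infimum of the $e$ for which $A(r,b,j)\ll_{K,b}\delta^{-e}$ always holds. By H\"older's inequality it is increasing in $r$ and convex in $1/r$. Put $c=p/n$ and $t_l=cn_l$. We claim that for a suitable fixed $K$ and $1\le l<k$,
\begin{gather}
1+\eta-O(b)\le e(r,b,j)\le1+\eta-\eta b,\label{e1}\\
e(t_l,b,l)\le e(t_l,b,l+1),\label{e2}\\
e(p_l,b,l+1)\le e\big(p_l,\tfrac{l+1}lb,l\big).\label{e3}
\end{gather}

The upper bound in (\ref{e1}) follows from the inequalities of H\"older and Minkowski and rescaling. The lower bound is the Bourgain--Guth argument. Fix a Schwartz function $\psi$ with $\|\psi\|_p=1$ and Fourier support in the ball of radius $K^{-k}$. For $x\in V$ put $c_R=\|f_R\psi(\cdot-x)\|_p$, and consider the squares with $c_R\ge K^{-2}\max c_{R'}$. As long as they are not transverse, remove a hundredth of them along a curve. This stops after $O(\log K)$ steps, and Lemma \ref{narrow} gives
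$$\Big\|\sum_Rf_R\psi(\cdot-x)\Big\|_p\ll K(\Av_Rc_R^q)^{1/q}+K^4\sum_{\text{transverse}}\prod_ic_{R_i}^{1/m}.$$
By the triangle inequality and Bernstein's inequality, the $L^p(dx)$-norm of each product is $\ll_K\delta^{-O(b)}A(r,b,j)$. Hence
$$\Dec(\delta)\le CK\Dec(K\delta)+O_{K,b}(\delta^{-e(r,b,j)-O(b)}),$$
with $C$ independent of $K$. We fix $K$ with $C<K^{\eta/2}$ and iterate to get (\ref{e1}).

For (\ref{e2}) put $\sigma=\delta^b$ and $r=t_l$, and note that $r\ge q$. On a ball $B$ with centre $x_0$ and radius $\sigma^{-l-1}$ put $g_\tau(x)=\|f_\tau\|_{r,x,\sigma^{-l}}$ and $c_\tau=\|f_\tau\|_{r,x_0,\sigma^{-l-1}}$. For $v\in\tau$, the set $\Pi_\tau$ has width $O(\sigma^{l+1})$ in the directions of $\ker\pi_v^l$. So $|f_\tau|^r$ is dominated by a rapidly decaying average of itself over plates of length $\sigma^{-l-1}$ in these directions and thickness $1$. It follows that on $B$ the function $g_\tau^r$ is dominated by a combination of indicator functions of $\sigma^{-l}$-neighbourhoods of translates of $\ker\pi_v^l$, with coefficient sum $\ll\sigma^{-n_l}c_\tau^r$. Omitting any $\tau$ with $c_\tau=0$, we have
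$$\Av_\tau g_\tau^q\le(\Av_\tau c_\tau^q)^{1-q/r}(\Av_\tau c_\tau^{q-r}g_\tau^r)^{q/r}.$$
Since $p/r=n/n_l$, we can apply (\ref{kbl}) to the last factor. Its hypotheses hold by Lemma \ref{trans} and compactness, after cutting each $R_i$ into $O_K(1)$ pieces. We obtain $\Av_B\prod_i(\Av_\tau g_\tau^q)^{p/(qm)}\ll_K\sigma^{-\eps}\prod_i(\Av_\tau c_\tau^q)^{p/(qm)}$, and integration over $x_0$ gives (\ref{e2}).

For (\ref{e3}), multiply each $f_\tau$ by a function comparable to the $p_l$-th root of the weight, with Fourier support in the ball of radius $\sigma^{l+1}$. Then apply the induction hypothesis along $V_l$, rescaled to $\tau$, with subsquares of side $\sigma^{(l+1)/l}$. As $q_l\le q$, this proves (\ref{e3}).

Now put
$$X_l=t_l\liminf_{b\to0}\frac{1+\eta-e(t_l,b,l)}b,\qquad Y_l=p_l\liminf_{b\to0}\frac{1+\eta-e(p_l,b,l+1)}b.$$
These numbers are positive and finite by (\ref{e1}). We have $p_l<t_l$ for $l<k$. So (\ref{e2}), (\ref{e3}), monotonicity and convexity give $cY_1\ge2X_1$ and
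\begin{align*}
(t_{l+1}-p_l)X_l&\ge(t_l-p_l)X_{l+1}+(t_{l+1}-t_l)Y_l&&(l<k),\\
\tfrac{l+1}{l+2}(t_{l+1}-p_l)Y_{l+1}&\ge(p_{l+1}-p_l)X_{l+1}+(t_{l+1}-p_{l+1})Y_l&&(l<k-1).
\end{align*}
Suppose that $cY_l\ge(l+1)X_l$. Since $c(p_{l+1}-p_l)=(l+1)(t_{l+1}-t_l)$, the first line gives
\begin{equation}\label{last}
c(t_{l+1}-p_{l+1})Y_l\ge(l+1)(t_l-p_l)X_{l+1},
\end{equation}
and then the second gives $cY_{l+1}\ge(l+2)X_{l+1}$. By induction (\ref{last}) holds for $l=k-1$. There the left-hand side is zero and the right-hand side is positive. This contradiction proves the theorem. \qed

\section{The exponential sum as a theta integral}
In this section we prove parts (1) and (2) of Proposition \ref{mainprop}. We put
$$N=\min(M,T^{1/3}),\qquad m=M/\sqrt T.$$

\subsection{The Jacobi group}
We recall some standard facts from \cite{Fo,MW}. Identify $\R^2$ with $\C$, and give phase space the coordinates $(w,p)\in\C^2$, where $p$ stands for the character $e(\Re pw)$. For a real polynomial $H$ of degree at most $2$ on phase space, let $\Op(H)$ be its Weyl quantization and put $\exp H=e^{2\pi i\Op(H)}$. These operators generate a Lie group $G$ acting on Schwartz functions on $\R^2$. Modulo scalars, $G$ is the group $\mathrm{Sp}_4(\R)\ltimes\R^4$ of affine symplectic maps of phase space, and
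\begin{equation}\label{egorov}
(\exp H)g=g\exp(H\circ g).
\end{equation}
We write $\partial_HF(g)=\frac d{ds}F(g\exp sH)|_{s=0}$.

Let $\Theta(\phi)=\sum_{n\in\Z^2}\phi(n)$. There is a subgroup of finite index in $\mathrm{Sp}_4(\Z)\ltimes\Z^4$ whose preimage $\Gamma\subset G$ satisfies $\Theta(\gamma\phi)=\chi_0(\gamma)\Theta(\phi)$ for a unitary character $\chi_0$. The space $\mathcal X=\Gamma\backslash G$ has a finite right invariant measure. Let $L_g$ be the preimage of $\Z^4$ under the linear part of $g$. Opening the square and applying Poisson summation and (\ref{egorov}), we get
\begin{equation}\label{poisson}
|\Theta(g\phi)|^2\le\sum_{(w_0,p_0)\in L_g}\Big|\int_\C\phi(w+w_0)\overline{\phi(w)}e(-\Re p_0w)\,dw\Big|.
\end{equation}

For $u\in\C$ and $z\in\F$ we define $k(u),g_z\in G$ by
$$k(u)\phi(w)=e(T\Re u)e^{-\Re u}\phi(e^{-u}w),\qquad g_z\phi(n)=m^{-1}\phi(A_zn/m),$$
where $A_z(n_1,n_2)=y^{-1/2}(n_1+n_2z)$. The homomorphism $k$ acts by $(w,p)\mapsto(e^uw,e^{-u}p)$, and $L_{g_z}=\{(\lambda/m,im\bar\mu):\lambda,\mu\in\Lambda\}$. We use the affine coordinates
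$$X=N\big(w/\sqrt T-1\big),\qquad P=N^2\big((w+p)/\sqrt T-2\big).$$
In these coordinates
\begin{equation}\label{kaction}
k(u)(X,P)=\big(N(e^u-1)+e^uX,\ 2N^2(\cosh u-1)+2N(\sinh u)X+e^{-u}P\big).
\end{equation}
Let $\mathfrak h$ be the set of $H$ whose coefficients in the real and imaginary parts of $X,P$ are at most $1$ in absolute value. Since $N^3\le T$, brackets of elements of $\mathfrak h$ lie in $O(1)\mathfrak h$.

A \emph{packet} is a function $NT^{-1/2}\psi(X)e(T\log|w|)$, where $\psi$ is supported in $|X|\le2$ and has derivatives of each order bounded independently of $T$. The operator $\Op(P)$ acts on $\psi$ as $X^2/(1+X/N)+N^3(\pi iT)^{-1}\partial_X$. Hence $\Op(H)$ maps packets to packets for $H\in\mathfrak h$.

Fix a smooth even function $\eta$ of integral $1$, supported in the unit disc, and consider the packet
$$\phi_0(w)=N|w|^{-1}\eta\big(N\log(w/\sqrt T)\big)e\big(T\log|w/\sqrt T|\big).$$
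Put $F_0(g)=\Theta(g\phi_0)$. Every derivative $\partial_{H_1}\cdots\partial_{H_j}F_0$ with $H_i\in\mathfrak h$ has the same form, with another packet.

Choose a smooth function $a$ with bounded derivatives and support in $|u|\le10$ such that $\sum_{j\in\Z}a(u+2\pi ij)=b(e^{\Re u})$. The operator $k(u)$ only shifts the argument of $\eta$ in $\phi_0$ by $-Nu$. Since $\eta$ is even,
$$\int a(u)k(u)\phi_0(w)\,du=\frac{e(T\log|w/\sqrt T|)}{N|w|}\big(b(|w|/\sqrt T)+O(N^{-2})\big),$$
and the left-hand side is supported in $|w|\asymp\sqrt T$. Therefore
\begin{equation}\label{ZF}
|Z(z,M)|=N\Big|\int a(u)F_0(g_zk(u))\,du\Big|+O(1).
\end{equation}

\subsection{Applying the decoupling inequality}

\begin{prop}\label{orbit}
Let $\omega\ge1$ be a function on $\mathcal X$ with $\int\omega^2\ll1$ and $\omega(g\exp H)\asymp\omega(g)$ for $H\in\mathfrak h$. Let $F$ be a smooth function on $G$ with $F(\gamma g)=\chi_0(\gamma)F(g)$ for $\gamma\in\Gamma$, and suppose that
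$$\partial_{H_1}\cdots\partial_{H_j}F\ll_{j,\eps}T^{j\eps}\omega^{1/2}\qquad(j\ge0,\ H_i\in\mathfrak h).$$
If $\mathcal Z$ is separated and $y\le T^{1/3}$ on $\mathcal Z$, then
$$\sum_{z\in\mathcal Z}\Big|N\int a(u)F(g_zk(u))\,du\Big|^{32}\la T^{10}\max_{z\in\mathcal Z}\Big(\int_{|u|\le50}\omega(g_zk(u))^2du\Big)^7.$$
\end{prop}

\begin{proof}
\textbf{Step 1: a mean value over $\mathcal X$.} For a square $\tau\subset\C$ and a measurable function $|\beta|\le1$ put
$$I_\tau(g)=\Av_{u\in\tau}\beta(u)F(gk(u)),\qquad W_\tau(g)=\Av_{u\in\tau}\omega(gk(u))^2.$$
Let $B(\sigma)$ be the supremum of $\int_{\mathcal X}|I_\tau|^{32}W_\tau^{-7}$ over all $\beta$ and all $\tau$ of side $\sigma$. As $|I_\tau|^4\ll W_\tau$, we have $B(\sigma)\ll1$. If $\tau$ is divided into equal squares $\theta$, then for any $c_\theta\ge0$ H\"older's inequality gives
\begin{equation}\label{holder}
(\Av_\theta c_\theta^4)^8W_\tau^{-7}\le\Av_\theta c_\theta^{32}W_\theta^{-7}.
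\end{equation}
In particular $B(\sigma)\le B(\sigma/2)$. Let $J\asymp T^\eps$ be a power of two. We will show that
\begin{equation}\label{rec}
B(\sigma)\ll J^{-32+\eps}B(\sigma/J)+T^{-100}\qquad\text{for }J^6/N\le\sigma\le J^{-4}.
\end{equation}
Iterating $O(1/\eps)$ times then gives
\begin{equation}\label{mean}
B(40)\la N^{-32}.
\end{equation}

By right invariance we may centre $\tau$ at $0$. By the definition of $V_4$, we can choose for $h\in V_4$, linearly in $h$, a real polynomial $\tilde h$ of degree at most $2$ on $\C^2$ with $\tilde h(u,u^2)=h(u)$. Put $n=N\sigma$ and $H_h=\tilde h(X/n,P/n^2)$. For $u\in\tau$, formula (\ref{kaction}) gives $H_h\circ k(u)=\xi_u(h)+r_u(h)$, where the constant term $\xi_u(h)$ and the remainder $r_u(h)$ are linear in $h$ and satisfy
$$\xi_u(h)=h(u/\sigma)+O(\sigma|h|),\qquad r_u(h)\in O(|h|/n)\mathfrak h.$$
By (\ref{egorov}),
$$F(g\exp(H_h)k(u))=e(\xi_u(h))F(gk(u)\exp r_u(h)).$$

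Let $\Psi$ be a smooth cutoff to $|h|\ll J^5$. The function $\Psi(h)F(gk(u)\exp r_u(h))$ has $j$-th derivatives $\ll J^{-5j}\omega(gk(u))^{1/2}$. Its Fourier transform is therefore negligible outside the ball of radius $J^{-4}$. Divide $\tau$ into $J^2$ squares $\theta$. Up to an error of $L^{32}$-norm $O(T^{-100}W_\theta(g)^{1/4})$, the function $\Psi(h)I_\theta(g\exp H_h)$ has Fourier support in $\Pi_{\theta/\sigma}$. Since $I_\tau=J^{-2}\sum I_\theta$, Theorem \ref{dec} with $k=4$ and (\ref{holder}) give
$$\int\frac{|\Psi(h)I_\tau(g\exp H_h)|^{32}}{W_\tau(g)^7}dh\ll J^{-32+\eps}\Av_\theta\int\frac{|\Psi(h)I_\theta(g\exp H_h)|^{32}}{W_\theta(g)^7}dh+T^{-100}W_\tau(g).$$
On the support of $\Psi$ we have $W_\theta(g)\asymp W_\theta(g\exp H_h)$. Integrating over $g\in\mathcal X$ and using right invariance proves (\ref{rec}).

\textbf{Step 2: passing to points.} Let $\tau$ be the square of side $40$ centred at $0$. For $|v|\le1$ we have
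$$\int a(u)F(g_zk(u))\,du=\int_\tau a(u+v)F(g_zk(v)k(u))\,du.$$
By Fourier inversion of $a$, it suffices to bound $N^{32}\sum_z\int_{|v|\le1}|I_\tau(g_zk(v))|^{32}dv$ uniformly in $\beta$.

Let $\mathfrak b$ be the set of polynomials $H(w/\sqrt T,p/\sqrt T)$, where $H$ is real of degree at most $2$, has no constant term, and has coefficients in $[-1,1]$. Let $\mathcal B$ be the image of $\exp\mathfrak b$ modulo scalars. Its elements have linear part $1+O(1/T)$ and translation part $O(T^{-1/2})$, and its measure is $\asymp T^{-10}T^{-2}$.

For $H\in\mathfrak b$ and $u\in\tau$ we have $H\circ k(u)\in O(1)\mathfrak h$. Hence $W_\tau$ varies by a bounded factor on $g\mathcal B$, and $T^{-\eps}\partial_HI_\tau$ is a bounded combination of averages to which Step 1 applies. Apply Sobolev's inequality on the $14$-dimensional cube $\mathfrak b$; first derivatives suffice, since $32>14$. By (\ref{mean}) we obtain
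$$|I_\tau(g)|^{32}\ll T^{12}W_\tau(g)^7\int_{\mathcal B}\Phi(gg')\,dg',\qquad\text{where }\Phi\ge0,\quad\int_{\mathcal X}\Phi\la N^{-32}.$$
It remains to prove that
\begin{equation}\label{mult}
\sum_{z\in\mathcal Z}\int_{|v|\le1}\int_{\mathcal B}\Phi(g_zk(v)g')\,dg'\,dv\ll T^{-2}\int_{\mathcal X}\Phi.
\end{equation}

We work modulo scalars. Fix $g\in g_{z'}k(v')\mathcal B$, and suppose that $\gamma g\in g_zk(v)\mathcal B$ with $\gamma\in\Gamma$. Then $g_z^{-1}\gamma g_{z'}$ has linear part $k(v-v')+O(1/T)$ and translation part $O(T^{-1/2})$. The maps $g_z^{\pm1}$ and $g_{z'}^{\pm1}$ are block diagonal of norm $\ll T^{5/12}$. As $\gamma$ is integral, it must be linear and block diagonal. It is thus given by some $\gamma_1\in\mathrm{GL}_2(\Z)$ with
$$A_z\gamma_1A_{z'}^{-1}=e^{v-v'}+O(1/T).$$
Hence $\det\gamma_1=1$, and the corresponding translate of $z$ lies within distance $O(1/T)$ of $z'$. Since $\Im z'\le T^{1/3}$ and $\mathcal Z$ is separated, there are $O(1)$ such pairs $(z,\gamma_1)$. For each of them, $v$ lies in a set of area $O(T^{-2})$. Unfolding now gives (\ref{mult}).
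\end{proof}

\subsection{Bounds on the height}
In this subsection $M\ge T^{1/3}$, so that $N=T^{1/3}$. Then $\|(w,p)\|^2=|w|^2/N+N|w+p|^2$ is the Euclidean norm in a symplectic basis. Put
$$\alpha(g)=\sum_{v\in L_g}e^{-\|v\|^2}.$$
Then $\alpha(g\exp H)\asymp\alpha(g)$ for $H\in\mathfrak h$, and all derivatives of $\alpha$ along $\mathfrak h$ are $O(\alpha)$.

On the support of a packet, $T\log|w|$ differs from $-\Re w^2/2$ by an affine function and a function of $X$ with bounded derivatives. So the integral in (\ref{poisson}) decays rapidly in $\|(w_0,p_0)\|$, and
\begin{equation}\label{Fbound}
\partial_{H_1}\cdots\partial_{H_j}F_0\ll_j\alpha^{1/2}\qquad(H_i\in\mathfrak h).
\end{equation}
By reduction theory, $L_g$ has successive minima comparable to $a_1,a_2,a_2^{-1},a_1^{-1}$ with $a_1\ll a_2\ll1$. Thus $\alpha\asymp(a_1a_2)^{-1}$. The Haar measure on a Siegel set is $a_1^4a_2^2\,d^\times a_1\,d^\times a_2$ in these variables, and so $\int_{\mathcal X}\alpha^2\ll1$.

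\begin{lemma}\label{height}
For $y\le N$ and $Y\ge1$, the set of $|u|\le50$ with $\alpha(g_zk(u))\ge Y$ has measure
$$\la\Big(1+\frac{yN^2}{M^2}\Big)\frac1{Y^2}+\frac y{NY}\mathbf 1_{Y\ll y}.$$
\end{lemma}

\begin{proof}
We may assume that $Y/(1+m^2)$ is large. Put $\zeta=e^{-2u}$. If $u$ is in the set, then there are independent vectors $(w_j,p_j)=(\lambda_j/m,im\bar\mu_j)\in L_{g_z}$, $j=1,2$, such that $r_j=\zeta w_j+p_j$ satisfy
$$w_1w_2\ll N/Y,\qquad w_1r_2,\ w_2r_1\ll1/Y,\qquad r_1r_2\ll1/(NY).$$
Put $A=\Im\bar w_1w_2$, $A'=\Im\bar p_1p_2$, $B=\bar p_1w_2-\bar p_2w_1$ and $\Omega=p_1w_2-p_2w_1$. Expanding $r_1w_2-r_2w_1$, $\bar r_1w_2-\bar r_2w_1$ and $\Im\bar r_1r_2$, we find
\begin{equation}\label{pl}
A\ll\frac NY,\qquad\Omega,\ B+2iA\bar\zeta\ll\frac1Y,\qquad A|\zeta|^2+\Im(B\zeta)+A'\ll\frac1{NY}.
\end{equation}
Here $A\in m^{-2}\Z$ and $A'\in m^2\Z$.

Write $\lambda_j=y^{-1/2}l_j(z)$ and $\mu_j=y^{-1/2}l_j^*(z)$ with integral linear polynomials $l_j,l_j^*$, and put $Q(s,s')=l_1^*(s)l_2(s')-l_2^*(s)l_1(s')$. Then $B=-iQ(z,z)/y$ and $\Omega=iQ(\bar z,z)/y$. The integer $\Re\Omega$ vanishes by (\ref{pl}), which means that $Q=c_2ss'+c_1(s+s')+c_0$ is symmetric. Taking determinants gives $c_0c_2-c_1^2=\pm AA'$. Moreover
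\begin{equation}\label{cs}
c_2y\ll|B|+|\Omega|,\qquad c_2x+c_1\ll|B|,\qquad c_2|z|^2+2c_1x+c_0\ll y/Y.
\end{equation}

\textbf{Case 1: $A\ne0$.} Let $|A|\asymp R$, where $T^{-2\eps}\ll R\ll N/Y$. By (\ref{pl}) we have $B\ll R$ and $A'=A|\zeta|^2+O(1/Y)\ne0$. By (\ref{cs}) the number of $Q$ is
$$\ll(1+R/y)(1+R)(1+y/Y)\la RN/Y.$$
By the divisor bound, each $Q$ allows $\la1$ pairs $(A,A')$. The last condition in (\ref{pl}) then confines $\zeta$ to an annulus or disc of area $\ll(NYR)^{-1}$. The total measure is $\la Y^{-2}$.

\textbf{Case 2: $A=0$.} Now $B\ll1/Y$, so that $c_2=c_1=0$ and $c_0\ll y/Y$. The last condition in (\ref{pl}) reads $A'-c_0y^{-1}\Re\zeta\ll1/(NY)$. If $c_0=0$, then $A'\ne0$ because the two vectors are independent, and this contradicts $m^2\ge1/N$. So $c_0\ne0$ and $Y\ll y$. For each $c_0$ there are $\ll1+|c_0|/(ym^2)$ values of $A'$, and each gives measure $\ll y/(|c_0|NY)$. The total is $\la y/(NY)+y/(Nm^2Y^2)$, and $Nm^2=M^2/N^2$.
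\end{proof}

\subsection{Proof of Proposition \ref{mainprop} (1) and (2)}
Let first $M\ge T^{1/3}$. Lemma \ref{height} and the trivial bound $\alpha(g_zk(u))\ll T^{O(1)}$ give $\int_{|u|\le50}\alpha(g_zk(u))^2du\la y$. Part (1) follows from (\ref{ZF}), (\ref{Fbound}) and Proposition \ref{orbit} with $F=F_0$ and $\omega=\alpha$.

For part (2) put $Y_0=T^{1/66}\le N/y$. Take $\omega=\min(\alpha,Y_0)$ and $F=F_0\,\psi(\alpha/Y_0)$, where $\psi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. By Lemma \ref{height} we have $\int_{|u|\le50}\omega(g_zk(u))^2du\la1$. So Proposition \ref{orbit} with $\mathcal Z=\{z\}$ shows that $F$ contributes $\la T^{5/16}$ to (\ref{ZF}). By (\ref{Fbound}) and Lemma \ref{height}, the contribution of $F_0-F$ is
$$\la N\big(Y_0^{-3/2}+yN^{-1}Y_0^{-1/2}\big)\ll T^{41/132}\le T^{5/16}.$$

It remains to prove (1) for $M<T^{1/3}$, where $N=M$. We may assume that $y\asymp y_0$ on $\mathcal Z$. Let $\mathcal O=\{\gamma g_zk(u):\gamma\in\Gamma,\ z\in\mathcal Z,\ |u|\le10\}$. For a packet $\phi$, the sum $\Theta(g_zk(u)\phi)$ consists of bounded terms, indexed by the points of $\Lambda$ in a disc of radius $O(1)$. So all derivatives of $F_0$ along $\mathfrak h$ are $O(y_0^{1/2})$ on $\mathcal O$.

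On $\mathcal O\exp\mathfrak h$ these derivatives are $O(T^C)$ by (\ref{poisson}), with $C$ independent of their order. Taylor's formula therefore extends the bound $O(y_0^{1/2})$ to $\mathcal O\exp(O(T^{-\eps})\mathfrak h)$. Convolve the indicator function of $\mathcal O\exp(T^{-\eps}\mathfrak h)$ on the right with a bump function of mass one on $\exp(T^{-\eps}\mathfrak h)$. This gives a function $\psi$ on $\mathcal X$ which equals $1$ on $\mathcal O$, is supported in $\mathcal O\exp(O(T^{-\eps})\mathfrak h)$, and has $j$-th derivatives $O(T^{j\eps})$ along $\mathfrak h$. Part (1) follows from (\ref{ZF}) and Proposition \ref{orbit} with $F=y_0^{-1/2}\psi F_0$ and $\omega=1$. \qed

\section{A bound for sums with few rows}
In this section we prove Proposition \ref{mainprop} (3). Here the whole orbit may lie in a cusp of $\mathcal X$. We therefore write $\lambda=y^{-1/2}(cz+d)$, sum over $d$, and use $c$ as an averaging parameter.

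\subsection{A weighted mean value of cubic Weyl sums}
Let $\mu>0$ and $L=\max(1,\mu^{-1/3})$. With $\|\cdot\|$ now denoting the distance to $\Z$, put
$$\omega(\alpha)=\sum_{|j|\le L}(1+L\|2j\alpha\|)^{-1}.$$
Then $1\le\omega(\alpha+\beta)\le(1+2L^2|\beta|)\omega(\alpha)$. The integral of $\omega$ over an interval of length $\Delta\gg1/L$ is $\ll\Delta\log^2(2L)$. For an interval $I$ and $\boldsymbol\alpha\in(\R/\Z)\times\R^2$ put
$$S_I=\sum_{j\in I}e(\alpha_1j+\alpha_2j^2+\alpha_3j^3),\qquad W_I=\sum_{j\in I}\omega(\alpha_2+3j\alpha_3).$$
Write $S^*=\max_{n'\le n}|S_{(0,n']}|$ and $W=W_{(0,n]}$.

\begin{lemma}\label{cubic}
Suppose that $L\le n\le T$ and $\Delta\gg1/L+n\mu$. Then
$$\int(S^*)^{12}W^{-5}\,d\mathfrak m\la n\Delta\mu,\qquad d\mathfrak m=\Big(1+\frac{|\alpha_2|}\Delta\Big)^{-2}\Big(1+\frac{|\alpha_3|}\mu\Big)^{-14}d\boldsymbol\alpha.$$
\end{lemma}

\begin{proof}
Put $\mathcal M(I)=\int|S_I|^{12}W_I^{-5}d\mathfrak m$. By completion in $\alpha_1$, it suffices to bound $\mathcal M((0,n])$. Let $J\asymp T^\eps$ be an integer. Divide an interval $I\subset(0,n]$ of length $\ell\ge J^2L$ with left end $j_0$ into $J$ equal intervals $I'$.

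Perturb the phase by $\sum_{i=1}^3\beta_i((j-j_0)/\ell)^i$. For $|\boldsymbol\beta|\le rJ^3$, the numbers $\alpha_2+3j\alpha_3$ with $j\in I$ change by $O(r/L^2)$, while $\alpha_3$ changes by $O(r\mu)$ and $\alpha_2$ by $O(r\Delta)$. So the weights $W_{I'}$ and the density of $\mathfrak m$ change by factors $\ll(1+r)^{O(1)}$. Apply (\ref{bdg}) in $\boldsymbol\beta$ with $k=3$ and exponent $12$, after multiplying by a Schwartz cutoff at scale $J^3$ with Fourier support in the ball of radius $J^{-3}$. Then use $(\sum c_{I'}^2)^6\le W_I^5\sum c_{I'}^{12}W_{I'}^{-5}$ and integrate against $\mathfrak m$. This gives $\mathcal M(I)\ll J^\eps\sum\mathcal M(I')$.

After $O(1/\eps)$ steps we reach intervals with length in $[L,J^2L]$. Cut these into pieces of length $\asymp L$, remove the cubic term by partial summation, and apply Weyl differencing. We get $|S_I|^2\la(1+|\alpha_3|/\mu)^2W_I$, which is trivial if $L=1$. Hence
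$$\mathcal M((0,n])\la\int W(1+|\alpha_3|/\mu)^{12}d\mathfrak m\la n\Delta\mu.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{mainprop} (3)}
By (\ref{triv}) we may assume $M\ge T^{5/16}$. Put
$$C=My^{-1/2}\le T^{1/3},\qquad R=My^{1/2}\le T^{2/3},\qquad n=\lfloor RT^{-1/4}\rfloor,\qquad\Delta=T/R^2.$$
For fixed $c$ let $f(s)=T\log|cz+s|$, so that $f^{(j)}(s)=(-1)^{j-1}(j-1)!\,T\Re(cz+s)^{-j}$. Shift $d$ by $1,\dots,n$. Since $Tn^4\le R^4$, Taylor's formula and partial summation give
\begin{equation}\label{shift}
Z(z,M)\ll\frac1{Mn}\sum_{|cz+d|\asymp R}S^*(\boldsymbol\alpha(c,d)),\qquad\boldsymbol\alpha(c,d)=\Big(f'(d),\frac{f''(d)}2,\frac{f'''(d)}6\Big).
\end{equation}
Here $c\ll C$. The third derivative vanishes, to first order, on three non-horizontal lines. So each row has $\ll\varrho R+1$ points with $|f'''(d)|\le\varrho T/R^3$. The points with $c=0$ or $|f'''(d)|\le T^{4/5}/R^3$ contribute $\ll y^{1/2}+MT^{-1/5}\ll T^{3/10}$.

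We divide the other points into $O(\log^2T)$ classes, given by $|c|\asymp C_1$ and $|f'''(d)|\asymp\mu=\varrho T/R^3$ with $T^{-1/5}\ll\varrho\ll1$. Fix a class $\mathcal P$. It has $\ll\varrho C_1R$ elements, and the hypotheses of Lemma \ref{cubic} hold. We claim that
\begin{equation}\label{sumw}
\sum_{\mathcal P}\omega(\alpha_2+3j\alpha_3)\la C_1R/\varrho\qquad(0\le j\le n).
\end{equation}
This is trivial if $L=1$. Otherwise fix $c$. The function $(f''+jf''')/2$ has size $O(\Delta)$, and its derivative has size $\asymp\mu=L^{-3}$ on the $O(1)$ relevant intervals. So the sum over $d$ is $\ll\mu^{-1}\int_{|\alpha|\ll\Delta}\omega\la R/\varrho$, which proves (\ref{sumw}).

Divide $(\R/\Z)\times\R^2$ into boxes of size $n^{-1}\times n^{-2}\times n^{-3}$. Let $\nu(c,d)$ be the number of points of $\mathcal P$ whose image lies in the same box as $\boldsymbol\alpha(c,d)$. We claim that
\begin{equation}\label{nu}
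\nu\ll(1+\delta C^2/C_1)\,\omega(\alpha_2),\qquad\delta=T^{-1/4}.
\end{equation}
Write $R/(cz+d)=\xi+i\eta$. The box fixes $\beta_2,\beta_3$ with $\xi^2-\eta^2=\beta_2+O(\delta)$ and $\xi^3-3\xi\eta^2=\beta_3+O(\delta)$. Then $3\beta_2\xi-2\xi^3=\beta_3+O(\delta)$, and the derivative of the left-hand side in $\xi$ is $-3(\xi^2+\eta^2)+O(\delta)$, which has size $\asymp1$. So $\xi$ lies in $O(1)$ intervals of length $O(\delta)$. The same then holds for $\eta^2$ and for $(c/C)^2=\eta^2/(\xi^2+\eta^2)^2$. This leaves $\ll1+\delta C^2/C_1$ values of $c$.

For each $c$, the integer $d$ lies in $O(1)$ intervals of length $\ll(\mu n^2)^{-1}\ll L$ on which $f''=2\alpha_2+O(n^{-2})$. If $d$ and $d+j$ lie in one such interval and are both counted, then comparing first derivatives gives $\|2j\alpha_2\|\ll1/n\le1/L$. So there are $O(\omega(\alpha_2))$ values of $d$, and (\ref{nu}) follows.

The functions $S^*$ and $W$ vary by bounded factors on each box. Lemma \ref{cubic} therefore gives $\sum_{\mathcal P}(S^*)^{12}W^{-5}\nu^{-1}\la n^7\Delta\mu$. By H\"older's inequality, (\ref{sumw}) and (\ref{nu}),
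$$\Big(\sum_{\mathcal P}S^*\Big)^{12}\la n^7\Delta\mu\Big(\sum_{\mathcal P}W\Big)^5\Big(\sum_{\mathcal P}\nu\Big)|\mathcal P|^5\la n^{12}T^2R^6C^{11}(1+\delta C).$$
Since $M^2=CR$ and $C\le T^{1/3}$, we conclude from (\ref{shift}) that
$$Z(z,M)\la\big(T^2C^5(1+T^{-1/4}C)\big)^{1/12}+T^{3/10}\ll T^{5/16}.$$
This completes the proof of Proposition \ref{mainprop}, and with it the proofs of Theorems \ref{main} and \ref{moment}. \qed

\section{On the uniform sup norm conjecture}

\begin{proof}[Proof of Theorem \ref{range}]
If $y\ge t^{19/39}$, then $X\le t^{20/39}$. Lemma \ref{cusp} with $k=5$ gives
$$E^\circ(z,1/2+it)\la t^{1/20}X^{3/8}+X^{19/40}+X^{1/2}t^{-1/50}+y^{1/2}\ll t^{19/78}+y^{1/2}\ll y^{1/2}.\qedhere$$
\end{proof}

We do not prove (\ref{conj}) for smaller $y$. Already at $z=i$ it is the Lindel\"of hypothesis for the Dedekind zeta function of $\mathbb Q(i)$.

\end{document}
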